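\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[all]{xy}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Zp}{\mathbb{Z}_p}
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\bfm}{\mathbf{m}}
\newcommand{\lra}{\longrightarrow}
\newcommand{\ps}[1]{[[#1]]}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\cd}{cd}
\DeclareMathOperator{\gr}{gr}

\numberwithin{equation}{section}

\begin{document}
\title{On $p$-class field towers of infinite virtual cohomological dimension}
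\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}\footnotesize
\noindent Let $K$ be a number field and $G_K$ the Galois group of its $p$-class field tower. This group is finitely presented by a theorem of Shafarevich. We show that the higher finiteness properties can fail. For all but finitely many primes $p$, we construct number fields $K$ such that $G_K$ has an abelian normal subgroup of infinite rank, and hence has infinite virtual cohomological dimension. We then show that $H^3(G_K,\Fp)$ is infinite for the same fields. The method is to force two infinite normal subgroups of a tame Galois group to commute, using only finitely many Chebotarev conditions.
\end{abstract}

\section{Introduction}

We fix an odd prime $p$. For a number field $K$, write $G_K$ for the Galois group of the maximal unramified pro-$p$ extension of $K$, that is, of its Hilbert $p$-class field tower. The group $H^1(G_K,\Fp)$ is finite by class field theory, and $H^2(G_K,\Fp)$ is finite by a theorem of Shafarevich \cite{Sh}. Thus $G_K$ is finitely presented. It can be infinite, as Golod and Shafarevich \cite{GS} showed.

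Much more is known if one allows ramification at a finite set of primes containing those above $p$. The resulting Galois group has cohomological dimension at most two, and its cohomology groups with coefficients in $\Fp$ are all finite (see \cite[Chapters VIII and X]{NSW}). The proofs rest on extracting $p$-power roots of units, which is not possible in an unramified tower. Moreover $G_K$ can have torsion: by a theorem of Ozaki \cite{Oz}, every finite $p$-group is of the form $G_K$. The basic finiteness questions for class field towers therefore take the following form.
\begin{enumerate}
\item[(1)] Does $G_K$ always have an open subgroup of finite cohomological dimension?
\item[(2)] Is $H^i(G_K,\Fp)$ finite for every $i$?
\end{enumerate}

The results available on such questions go in the positive direction. Labute \cite{La}, building on the work of Anick \cite{An}, found the first tamely ramified pro-$p$ Galois groups of cohomological dimension two. Schmidt \cite{Sc} proved that one can always reach dimension two by allowing ramification at finitely many further tame primes; see \cite{FHL} for a recent refinement. Hamza \cite{Ha} obtained groups of larger finite dimension for extensions with prescribed ramification and splitting. In the unramified case, Hajir, Maire and Ramakrishna \cite{HMR} studied $H^2(G_K,\Fp)$ by means of the Galois structure of the units in the tower. As far as we know, questions (1) and (2) have both remained open.

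In this paper, we answer both of them in the negative. Let $p>1559$ be a prime which does not divide the class number of $\Q(\mu_5,2^{1/1559})$. We prove that \emph{there are infinitely many number fields $K$ such that $G_K$ has a closed abelian normal subgroup which is not finitely generated, and such that $H^3(G_K,\Fp)$ is infinite} (see Theorem \ref{main}). No open subgroup of such a group has finite cohomological dimension.

Let us describe the difficulty and the way around it. The Chebotarev density theorem lets one prescribe the leading terms of the relations of a Galois group, and nothing more. In Labute's theory of mild groups, the leading terms are so independent that the remaining terms do not matter. An infinite abelian normal subgroup requires the opposite behaviour, since infinitely many commutators have to vanish exactly. We obtain these identities from an involution. We work with a square of number fields
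\[ \xymatrix@R=8pt@C=14pt{ & k \ar@{-}[dl]_{2}\ar@{-}[dr] & \\ k_1\ar@{-}[dr] & & k_2\ar@{-}[dl]^{2} \\ & k_0 & } \]
and with tame Galois groups $G$, $G_1$, $G_2$ and $Q$ over $k$, $k_1$, $k_2$ and $k_0$ respectively. The generator $\sigma$ of $\Gal(k/k_1)$ acts on $G$. We choose the ramified primes so that the kernel $N$ of $G\to G_2$ is finitely generated, with generators fixed by $\sigma$. This is a condition on leading terms only. It forces $\sigma$ to act trivially on $N$, and hence forces $N$ to commute with the kernel $R$ of $G\to G_1$. So $N\cap R$ is abelian. To make it large, we arrange that the fundamental unit of $k_0$ gives a redundant relation in $Q$, while no relation of $G_1$ is redundant. Infinitely many independent cup products on $R/(N\cap R)$ then vanish on $R$, and this shows that $N\cap R$ has infinite rank.

Several ingredients have well-known antecedents. Our treatment of $G_1$ and $Q$ adapts the Hilbert series method of \cite{An, La, Fo} to generators of order $p$, and we prescribe linking numbers as in \cite{La}. Producing a finitely generated kernel by means of conjugation relations is the idea of the Rips construction \cite{Ri}. The use of products and fibre products to break finiteness properties of discrete groups goes back to Stallings \cite{St}; see also Bieri \cite{Bi} and Baumslag, Bridson, Miller and Short \cite{BBMS}.

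The paper is organized as follows. Section \ref{group sec} contains the group theory, namely a family of pro-$p$ groups of virtual cohomological dimension two. In Section \ref{arith sec}, we recall the presentation of tame Galois groups and explain how to prescribe it. The groups $G$, $G_1$, $G_2$ and $Q$ are constructed in Section \ref{constr sec}, where we also prove that $N$ and $R$ commute. Finally, in Section \ref{coh sec}, we prove the main theorem and indicate what it leaves open.

\section{Pro-$p$ groups generated by elements of order $p$} \label{group sec}

Subgroups of pro-$p$ groups are always closed, and generation is meant topologically. We write $H^i(G)$ and $H_i(G)$ for cohomology and homology with coefficients in $\Fp$, and $\chi(G)=\sum_i(-1)^i\dim H^i(G)$ when this makes sense. The Frattini subgroup of $G$ is denoted by $\Phi(G)$.

\begin{lemma} \label{standard}
\begin{enumerate}
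\item[$(a)$] A homomorphism of pro-$p$ groups which is bijective on $H^1$ and injective on $H^2$ is an isomorphism.
\item[$(b)$] Let $U$ be an open subgroup of a pro-$p$ group $G$. Then $H^i(G)$ is finite for all $i\le j$ if and only if $H^i(U)$ is finite for all $i\le j$.
\item[$(c)$] An abelian pro-$p$ group of finite cohomological dimension is finitely generated.
\end{enumerate}
\end{lemma}

\begin{proof}
For (a), see \cite[(1.6.15)]{NSW}. In (b), one passes from $G$ to $U$ by Shapiro's lemma and d\'evissage. For the converse, we may therefore assume that $U$ is normal, and apply the Hochschild--Serre spectral sequence. A group as in (c) is torsion-free, so it is a product of copies of $\Zp$, and the number of copies is its cohomological dimension.
\end{proof}

\subsection{A family of graded algebras} \label{algebra subsec}

Let $\bfm=(m_s)_{s\in\Z/4\Z}$ be a quadruple of positive integers. Let $V$ be the $\Fp$-vector space with basis
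\[ w_{s,i}\quad(1\le i\le m_s),\qquad z_{s,j}\quad(1\le j\le m_{s+1}),\qquad s\in\Z/4\Z, \]
and put $w_{s,0}=0$. Let $T$ be the set of triples $(s,i,j)$ with $0\le i\le m_s$ and $1\le j\le m_{s+1}$. For $\tau=(s,i,j)\in T$, we set
\[ \xi_\tau=w_{s,i}+z_{s,j},\qquad \eta_\tau=w_{s+1,j}. \]
The vectors $\xi_\tau$ are nonzero and span $V$, and each $\eta_\tau$ is a linear combination of the $\xi_{\tau'}$ with $\tau'\ne\tau$. Let $\cR$ be the kernel of the surjection $\Fp^T\to V$ defined by the $\xi_\tau$. Writing $a=m_0+m_2$ and $b=m_1+m_3$, we have $|T|=ab+a+b$ and $\dim V=2(a+b)$. Hence
\[ r:=\dim\cR=ab-a-b. \]

Let $T'$ be a further finite set, possibly empty. For $\tau\in T'$, let $\xi_\tau$ be a new variable and put $\eta_\tau=w_{0,1}$. We give $V$ degree $1$ and the new variables degree $2$, and write $d_\tau$ for the degree of $\xi_\tau$. Let $A$ be the quotient of the tensor algebra on $V\oplus\bigoplus_{\tau\in T'}\Fp\xi_\tau$ by the relations
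\[ \xi_\tau^p=0,\qquad \xi_\tau\eta_\tau=\eta_\tau\xi_\tau\qquad(\tau\in T\cup T'). \]
We write $B(t)$ for the Hilbert series of a graded vector space $B$, and put
\[ \alpha_d(t)=\frac{t^d-t^{pd}}{1-t^{pd}},\qquad \alpha(t)=\sum_{\tau\in T\cup T'}\alpha_{d_\tau}(t). \]
If $\xi$ has degree $d$, then $\Fp[\xi]/(\xi^p)$ has Hilbert series $1/(1-\alpha_d)$.

\begin{lemma} \label{hilbert}
We have $1/A(t)=1-(1-t)\alpha(t)+rt$. For every $\tau\in T\cup T'$, the algebra $A$ is a free right module over $\Fp[\xi_\tau]/(\xi_\tau^p)$.
\end{lemma}

\begin{proof}
All the algebras below are connected graded Hopf algebras with primitive generators (double the degrees to avoid signs). Such an algebra is a free left and right module over every Hopf subalgebra \cite[Theorem 4.4]{MM}. Consequently, if $B_0$ is a Hopf subalgebra of both $B_1$ and $B_2$, then $B_1$ and $B_2$ embed in the amalgamated product $B=B_1*_{B_0}B_2$, and
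\begin{equation} \label{amalgam}
1/B(t)=1/B_1(t)+1/B_2(t)-1/B_0(t)
\end{equation}
(see \cite[\S5.1]{Le}). We build $A$ by successive amalgamations.

Let $W_s$ be the free algebra on $w_{s,1},\dots,w_{s,m_s}$, and put $W=(W_0*W_2)\otimes(W_1*W_3)$. Then $1/W(t)=(1-at)(1-bt)$. For each pair $(s,j)$, let $E_{s,j}$ be the free product of the algebras $\Fp[\xi_\tau]/(\xi_\tau^p)$ with $\tau=(s,i,j)$, $0\le i\le m_s$. The homomorphism $W_s\to E_{s,j}$ sending $w_{s,i}$ to $\xi_{(s,i,j)}-\xi_{(s,0,j)}$ is injective. Indeed, the matrices
\[ \begin{pmatrix}-w_{s,i}&-w_{s,i}^2\\ 1&w_{s,i}\end{pmatrix}\qquad(0\le i\le m_s) \]
have square zero, so they define a homomorphism $E_{s,j}\to M_2(W_s)$. The image of $\xi_{(s,i,j)}-\xi_{(s,0,j)}$ is upper triangular with lower right entry $w_{s,i}$, which proves the claim.

Starting from $W$, we now amalgamate with $E_{s,j}\otimes\Fp[w_{s+1,j}]$ over $W_s\otimes\Fp[w_{s+1,j}]$ for each $(s,j)$. We then amalgamate with $\Fp[\xi_\tau]/(\xi_\tau^p)\otimes\Fp[w_{0,1}]$ over $\Fp[w_{0,1}]$ for each $\tau\in T'$. The defining relations $[w_{s,i},w_{s+1,j}]=0$ of $W$ are differences of defining relations of $A$, so the resulting algebra is $A$. Since $\sum_s m_sm_{s+1}=ab$, formula \eqref{amalgam} gives
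\[ 1/A(t)=(1-at)(1-bt)+(1-t)\big(abt-\alpha(t)\big)=1-(1-t)\alpha(t)+rt. \]
The construction shows that $\Fp[\xi_\tau]/(\xi_\tau^p)$ is a Hopf subalgebra of $A$, whence the second assertion.
\end{proof}

\subsection{Groups of type $\bfm$}

\begin{defn} \label{type}
Let $\cF$ be the free pro-$p$ group on generators $x_\tau$, $\tau\in T\cup T'$, so that $H_1(\cF)=\Fp^T\oplus\Fp^{T'}$. A pro-$p$ group $G$ is \emph{of type $\bfm$} if it is the quotient of $\cF$ by relators
\[ x_\tau^p,\quad [x_\tau,y_\tau]\quad(\tau\in T\cup T'),\qquad \rho_1,\dots,\rho_r, \]
where the images of the $\rho_i$ in $H_1(\cF)$ form a basis of $\cR$, and the image of $y_\tau$ in $H_1(G)=V\oplus\Fp^{T'}$ lies in $\eta_\tau+\Fp^{T'}$.
\end{defn}

\begin{proposition} \label{cd2}
Let $G$ be of type $\bfm$, and let $U$ be an open normal subgroup of $G$ contained in $\Phi(G)$. Then $\cd U\le2$ and $\chi(U)=(r+1)[G:U]$. In particular, every procyclic subgroup of $G$ has infinite index.
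\end{proposition}

\begin{proof}
The ring $\Fp\ps{\cF}$ is the ring of noncommutative power series in the $X_\tau=x_\tau-1$. Give $X_\tau$ weight $d_\tau$, and give $\Omega=\Fp\ps{G}$ the induced filtration. Put $Y_\tau=y_\tau-1$. The kernel $J$ of $\Fp\ps{\cF}\to\Omega$ is the closed ideal generated by the elements
\begin{equation} \label{relators}
X_\tau^p,\qquad X_\tau Y_\tau-Y_\tau X_\tau,\qquad \rho_i-1.
\end{equation}
Taking their terms of lowest weight, we obtain a surjection $A\to\gr\Omega$.

Let $I$ be the augmentation ideal of $\Fp\ps{\cF}$. Every $f\in I$ is uniquely of the form $\sum f_\tau X_\tau$, and we put $\partial f=\sum f_\tau e_\tau\in\bigoplus\Omega e_\tau$. This identifies $I/JI$ with $\bigoplus\Omega e_\tau$. The kernel of the map $\bigoplus\Omega e_\tau\to\Omega$, $e_\tau\mapsto X_\tau$, is $J/JI$, and is generated as a left module by the images of \eqref{relators}. We have $\partial X_\tau^p=X_\tau^{p-1}e_\tau$ and
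\[ X_\tau^{p-1}\,\partial(X_\tau Y_\tau-Y_\tau X_\tau)=X_\tau^{p-1}(X_\tau\,\partial Y_\tau-Y_\tau e_\tau)=-Y_\tau X_\tau^{p-1}e_\tau . \]
Hence there is an exact sequence
\begin{equation} \label{resolution}
C_2\lra C_1\lra\Omega\lra\Fp\lra0,
\end{equation}
in which
\[ C_1=\bigoplus_\tau(\Omega/\Omega X_\tau^{p-1})\,e_\tau,\qquad C_2=\bigoplus_\tau(\Omega/\Omega X_\tau^{p-1})\,e'_\tau\oplus\bigoplus_{i=1}^r\Omega\,e''_i, \]
and $e'_\tau\mapsto\partial(X_\tau Y_\tau-Y_\tau X_\tau)$, $e''_i\mapsto\partial(\rho_i-1)$. Give $e_\tau$, $e'_\tau$ and $e''_i$ the weights $d_\tau$, $d_\tau+1$ and $1$. For a filtered module $C$, write $C_{(\nu)}$ for its quotient by the elements of weight greater than $\nu$. The maps in \eqref{resolution} respect the filtrations, and an element of $\Omega$ of weight greater than $\nu\ge0$ lifts to an element of $C_1$ of weight greater than $\nu$. Therefore
\begin{equation} \label{truncated}
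C_{2,(\nu)}\lra C_{1,(\nu)}\lra\Omega_{(\nu)}\lra\Fp\lra0
\end{equation}
is exact. We show by induction on $\nu$ that $\dim\Omega_{(\nu)}=\dim A_{(\nu)}$ and that the first map of \eqref{truncated} is injective.

Let $\mu<\nu$ and $\mu'=\mu-(p-1)d_\tau$. Right multiplication by $X_\tau^{p-1}$ gives an exact sequence
\[ (\Omega/\Omega X_\tau)_{(\mu')}\lra\Omega_{(\mu)}\lra(\Omega/\Omega X_\tau^{p-1})_{(\mu)}\lra0 . \]
By Lemma \ref{hilbert}, the analogous sequence for $A$ is also exact on the left. The two middle terms have the same dimension by induction, and each outer term for $\Omega$ has dimension at most that of its counterpart for $A$. So the outer terms have the same dimensions too. Now $A/A\xi_\tau^{p-1}$ has Hilbert series $t^{-d_\tau}\alpha_{d_\tau}(t)A(t)$. Writing $[f]_\nu$ for the sum of the coefficients of $f$ in degrees at most $\nu$, we conclude that
\[ \dim C_{1,(\nu)}=[\alpha A]_\nu,\qquad \dim C_{2,(\nu)}=[(t\alpha+rt)A]_\nu . \]
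Let $\kappa$ be the dimension of the kernel of the first map of \eqref{truncated}. By Lemma \ref{hilbert},
\[ \dim\Omega_{(\nu)}=1+[\alpha A]_\nu-[(t\alpha+rt)A]_\nu+\kappa=\dim A_{(\nu)}+\kappa . \]
Since $A$ surjects onto $\gr\Omega$, we get $\kappa=0$, which completes the induction.

It follows that $C_2\to C_1$ is injective. No $x_\tau$ lies in $\Phi(G)$, so $U\times\langle x_\tau\rangle$ acts freely on $G$ by left and right multiplication. Hence $\Omega/\Omega X_\tau^{p-1}$ is free of finite rank over $\Fp\ps{U}$, and \eqref{resolution} is a free resolution of $\Fp$ over $\Fp\ps{U}$ of length two. As $C_2\cong C_1\oplus\Omega^r$, we obtain $\chi(U)=(r+1)[G:U]$. This is greater than $1$, so $U$ is never procyclic, and the last assertion follows.
\end{proof}

\section{Arithmetic preliminaries} \label{arith sec}

In this section, $F$ is a number field in which $p$ is unramified, $E_F$ is its unit group, and $S$ is a finite set of primes of $F$ whose norms are congruent to $1$ modulo $p$. For an abelian group $B$, we write $B/p$ for $B\otimes\Fp$.

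\subsection{Tame Galois groups}

Let $F(S)$ be the maximal pro-$p$ extension of $F$ which is unramified outside $S$ and has ramification indices at most $p$, and put $G(F,S)=\Gal(F(S)/F)$. Thus $G(F,\emptyset)=G_F$. For $v\in S$, let $\cD_v$ be the Galois group of the maximal pro-$p$ extension of $F_v$ with ramification index $p$. Then
\[ \cD_v=\langle x_v\rangle\times\langle y_v\rangle\cong\Z/p\Z\times\Zp, \]
where $x_v$ generates the inertia subgroup. There is a homomorphism $\cD_v\to G(F,S)$, well defined up to conjugation, and we use the same letters for the images of $x_v$ and $y_v$.

\begin{lemma} \label{layer}
Let $L/F$ be a finite Galois subextension of $F(S)/F$. Let $S_L$ be the set of primes of $L$ above those primes of $S$ which are unramified in $L$. Then $L(S_L)=F(S)$.
\end{lemma}

\begin{proof}
Clearly $F(S)\subseteq L(S_L)$. Conversely, $L(S_L)$ is a Galois pro-$p$ extension of $F$, unramified outside $S$, with ramification indices at most $p$.
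\end{proof}

Let $B_S(F)$ be the subgroup of $F^\times/p$ consisting of the classes whose valuations are all divisible by $p$ and which are $p$-th powers in $F_v$ for every $v\in S$. The group $B_\emptyset(F)$ is an extension of the $p$-torsion subgroup of the class group by $E_F/p$. Therefore
\begin{equation} \label{Bdim}
\dim B_\emptyset(F)=r_1(F)+r_2(F)-1+\dim H^1(G_F).
\end{equation}

\begin{lemma} \label{koch}
The kernel of $H^2(G(F,S))\to\bigoplus_{v\in S}H^2(\cD_v)$ embeds canonically in the dual of $B_S(F)$.
\end{lemma}

\begin{proof}
Let $G_S$ be the Galois group of the maximal pro-$p$ extension of $F$ unramified outside $S$. By \cite[Theorem 11.3]{Ko} (see also \cite[\S10.7]{NSW}), the kernel of $H^2(G_S)\to\bigoplus_{v\in S}H^2(F_v,\Fp)$ embeds canonically in the dual of $B_S(F)$. So it suffices to show that a class $c$ in our kernel which inflates to zero in $H^2(G_S)$ is zero. The map $G_S\to G(F,S)$ lifts to the central extension defined by $c$. This extension splits over $\cD_v$, so every lift of $x_v$ has order dividing $p$. Hence the lifted map factors through $G(F,S)$, and $c=0$.
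\end{proof}

\subsection{Presentations}

For the rest of this section, suppose that $p$ does not divide the class number $h$ of $F$. For each $v\in S$, choose a surjection $\log_v:(\mathcal{O}_F/v)^\times\to\Fp$ and a generator $\pi_v$ of $v^h$. By class field theory, $x_v$ and $y_v$ can be normalized so that
\begin{equation} \label{H1}
H_1(G(F,S))=\bigoplus_{v\in S}\Fp x_v\Big/\Big\{\sum_{v\in S}\log_v(\varepsilon)x_v:\varepsilon\in E_F\Big\},
\end{equation}
and so that in this group
\begin{equation} \label{linking}
y_v=\sum_{v'\ne v}\log_{v'}(\pi_v)\,x_{v'}.
\end{equation}
Note that $B_S(F)$ is the kernel of $(\log_v)_{v\in S}:E_F/p\to\Fp^S$.

\begin{lemma} \label{presentation}
Suppose that $B_S(F)=0$. Then $G(F,S)$ has a presentation with generators $x_v$ $(v\in S)$ and relators $x_v^p$, $[x_v,y_v]$ $(v\in S)$ and $\rho_1,\dots,\rho_r$. Here $r$ is the rank of $E_F$, and the images of the $\rho_i$ in $\Fp^S$ form a basis of the image of $E_F$.
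\end{lemma}

\begin{proof}
The $x_v$ generate $G(F,S)$ by \eqref{H1}. Lift the $y_v$ to the free pro-$p$ group on $S$, and choose relations $\rho_i$ with the stated images, which is possible by \eqref{H1}. Let $G^*$ be the group so presented. The map $G^*\to G(F,S)$ is bijective on $H^1$. It is injective on $H^2$ by Lemma \ref{koch}, since each $\cD_v\to G(F,S)$ lifts to $G^*$. Now apply Lemma \ref{standard}(a).
\end{proof}

\subsection{Choice of primes} \label{choice subsec}

Let $E_{F,S}$ be the group of $S$-units. Let $F^\dagger_S$ be the compositum of $F(\mu_p,E_{F,S}^{1/p})$ with the maximal elementary abelian $p$-extension of $F$ unramified outside $S$.

\begin{lemma} \label{chebotarev}
Let a homomorphism $\lambda:E_{F,S}\to\Fp$ and a vector $(c_v)\in\Fp^S$ be given. There is $g\in\Gal(F_S^\dagger/F(\mu_p))$ with the following property. Every prime $\fq\notin S$ of $F$, prime to $p$, whose Frobenius is conjugate to $g$ has norm congruent to $1$ modulo $p$, and one can choose $\log_\fq$ and $\pi_\fq$ so that
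\[ \log_\fq|_{E_{F,S}}=\lambda\qquad\text{and}\qquad\log_v(\pi_\fq)=c_v\quad(v\in S). \]
\end{lemma}

\begin{proof}
The first condition is obtained by prescribing the Frobenius in the Kummer extension, and taking for $\log_\fq$ a power residue symbol. The class of $(\log_v\pi_\fq)_v$ in \eqref{H1} is, up to sign, $h$ times the Frobenius of $\fq$. So the second condition is obtained by prescribing the Frobenius in the abelian extension and multiplying $\pi_\fq$ by a unit. The two extensions are linearly disjoint over $F(\mu_p)$, because $\Gal(F(\mu_p)/F)$ acts on their Galois groups through the cyclotomic character $\omega\ne1$ and the trivial character respectively.
\end{proof}

The space $E_{F,S}/p$ is the direct sum of $E_F/p$ and the lines spanned by the $\pi_v$. Suppose that we enlarge $S$ by applying Lemma \ref{chebotarev} repeatedly. We can then prescribe at will the restriction of $\log_\fq$ to $E_F$ for every new prime $\fq$, and the number $\log_{v'}(\pi_v)$ for every pair $v\ne v'$ of which at least one member is new. At each step, we may also prescribe the Frobenius in any finite Galois extension of $F$ which is linearly disjoint from $F_S^\dagger$.

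\section{Commuting subgroups in tame Galois groups} \label{constr sec}

The following notation is kept for the rest of the paper. Put $n=1559$ and
\[ k_0=\Q(\sqrt5),\qquad k_1=k_0(2^{1/n}),\qquad k_2=\Q(\mu_5),\qquad k=k_1k_2 . \]
We assume that $p>n$ and that $p$ does not divide the class number of $k$. Then $p$ is unramified in these four fields and prime to their class numbers. The unit groups of $k_1$ and $k$ have ranks $n$ and $2n-1$. The spaces $E_{k_0}/p$ and $E_{k_2}/p$ are spanned by $\varepsilon_0=(1+\sqrt5)/2$.

Let $\sigma$ be the generator of $\Gal(k/k_1)=\Gal(k_2/k_0)$. If $\sigma$ acts on an $\Fp$-vector space $B$, we write $B^\pm$ for its eigenspaces and call their elements even and odd. For instance, $\dim(E_k/p)^-=n-1$.

The Galois closure of $\Q(2^{1/n})$ has degree prime to $p$ and is unramified at $5$ and $p$. It is therefore linearly disjoint from every $p$-extension of $\Q(\mu_{5p})$. Its Galois group contains an $n$-cycle. This allows us to require, in the next subsection, that the primes we choose be inert in $\Q(2^{1/n})$.

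\subsection{The groups $Q$ and $G_2$}

For $\bfm=(1,1,1,1)$, we have $|T|=8$ and $r=0$. By Subsection \ref{choice subsec} and Lemma \ref{presentation}, there is a set $S_0$ of eight rational primes, congruent to $1$ modulo $p$ and inert in both $k_2$ and $\Q(2^{1/n})$, such that
\[ Q=G(\Q,S_0) \]
is of type $(1,1,1,1)$ with $T'=\emptyset$. These primes are inert in $k$, and we regard them as primes of any subfield $F$ of $k$. For $v\in S_0$, the map $\log_v$ factors through the norm to the prime field, so it vanishes on $E_F$.

Choose a prime $l\equiv-1\pmod{5p}$ which is inert in $\Q(2^{1/n})$, and a prime $\fl$ of $k_2$ above it. Then $\sigma$ fixes $\fl$ and acts by $-1$ on $(\mathcal{O}_{k_2}/\fl)^\times/p\cong\Fp$. In particular $\log_\fl(\varepsilon_0)=0$, and so $k_2$ has an odd character $\psi$ of order $p$ which is ramified exactly at $\fl$.

By the Chebotarev density theorem, there is a prime $\fq$ of $k_2$ such that
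\[ \log_\fq(\varepsilon_0)\ne0\qquad\text{and}\qquad\psi(y_\fq)\ne0, \]
and such that the rational prime below $\fq$ splits completely in $\Q(\mu_{5p})$ and is inert in $\Q(2^{1/n})$. We put
\[ S_2=S_0\cup\{\fl,\fq,\sigma\fq\},\qquad G_2=G(k_2,S_2). \]
Every prime of $S_2$ is inert in $k/k_2$, and $B_{S_2}(k_2)=0$.

\begin{lemma} \label{G2}
The maximal pro-$p$ extension of $k_0$ contained in $k_2(S_2)$ is $k_0\Q(S_0)$, and its Galois group is $Q$. We have $H_1(G_2)^+\cong H_1(Q)$, and $H_1(G_2)^-$ has the basis $x_\fl$, $x_\fq-\sigma x_\fq$.
\end{lemma}

\begin{proof}
Let $\fq_0$ be the prime of $k_0$ below $\fq$. The prime of $k_0$ below $\fl$ has norm $l\not\equiv1\pmod p$, so the extension in question is $k_0(S_0\cup\{\fq_0\})$. Its Galois group surjects onto $Q$. This surjection is bijective on $H^1$ by \eqref{H1}, since $\varepsilon_0$ gives the relation $x_{\fq_0}=0$. It is injective on $H^2$, because $H^2(Q)$ embeds in $\bigoplus_{v\in S_0}H^2(\cD_v)$ by Lemma \ref{koch} and $\cD_v$ is unchanged by an unramified extension of degree prime to $p$. So it is an isomorphism. The remaining assertions follow from \eqref{H1}.
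\end{proof}

We fix a basis $u_0,\dots,u_9$ of $H_1(G_2)$ in which $u_0,\dots,u_7$ are even and $u_8,u_9$ are odd.

\subsection{The group $G_1$}

From now on, $T$, $V$ and $\cR$ are attached to $\bfm=(21,20,20,20)$, so that
\[ r=41\cdot40-41-40=n. \]
Define the \emph{colour} $c(\tau)\in\{0,\dots,9\}$ of $\tau=(s,i,j)\in T$ by the condition that $i-j$ be congruent to $2c(\tau)$ or $2c(\tau)+1$ modulo $20$. Put $\tau_0=(0,1,1)$.

\begin{lemma} \label{colours}
For each colour $c$, the vectors $\xi_\tau$ with $c(\tau)=c$ and $\tau\ne\tau_0$ span $V$. Fewer than $n-1$ elements of $T$ have colour $8$ or $9$.
\end{lemma}

\begin{proof}
Fix $s$, and view $(s,i,j)$ as an edge joining $w_{s,i}$ to $z_{s,j}$. The edges of colour $c$ with $1\le i,j\le20$ form a cycle of length $40$, and each remaining vertex is joined to this cycle by an edge of colour $c$. So the edges of colour $c$ form a connected graph on all the vertices, even after the removal of $\tau_0$. Since $w_{s,0}=0$ and $\xi_\tau$ is the sum of the two ends of $\tau$, every vertex lies in the span in question. For the second assertion, there are $81$ pairs $(s,j)$, and each of them gives at most $8$ triples of colour $8$ or $9$.
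\end{proof}

Let $\fq_{\tau_0}$ be the unique prime of $k_1$ above $\fq\cap k_0$.

\begin{proposition} \label{G1}
There are primes $\fq_\tau$ of $k_1$, and primes $v_\tau\mid\fq_\tau$ of $k$, for $\tau\in T\setminus\{\tau_0\}$, which do not lie above $S_2$ and have the following properties. Put $S_1=S_0\cup\{\fq_\tau:\tau\in T\}$.
\begin{enumerate}
\item[$(a)$] The group $G_1=G(k_1,S_1)$ is of type $\bfm$, with $T'=S_0$ and with generators $x_v$, $v\in S_1$.
\item[$(b)$] The image in $H_1(G_2)$ of the Frobenius of $v_\tau$ is a nonzero multiple of $u_{c(\tau)}$.
\item[$(c)$] For $\tau\ne\tau_0$, the prime $\fq_\tau$ is inert in $k$ if $c(\tau)\le7$ and split if $c(\tau)\ge8$. The maps $\log_{v_\tau}$ with $c(\tau)\ge8$ are linearly independent on $(E_k/p)^-$.
\end{enumerate}
\end{proposition}

\begin{proof}
We start from $S_0\cup\{\fq_{\tau_0}\}$ and add the other primes one at a time, as in Subsection \ref{choice subsec}.

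The linear form $\log_{\fq_{\tau_0}}$ on $E_{k_1}/p$ is nonzero, since $\log_\fq(\varepsilon_0)\ne0$ and $p\nmid n$. The $\tau_0$-coordinate is a nonzero linear form on $\cR$ by Lemma \ref{colours}. Both spaces have dimension $n$, so there is an isomorphism $E_{k_1}/p\to\cR$ whose $\tau_0$-coordinate is $\log_{\fq_{\tau_0}}$. We require $\log_{\fq_\tau}$ to be its $\tau$-coordinate. Then $B_{S_1}(k_1)=0$, and $H_1(G_1)=V\oplus\Fp^{S_0}$ with $x_{\fq_\tau}=\xi_\tau$.

Next we prescribe the numbers $\log_{v'}(\pi_v)$ in \eqref{linking}. For $v\in S_0$, we can make the $V$-component of $y_v$ equal to $w_{0,1}$, because the $\xi_\tau$ with $\tau\ne\tau_0$ span $V$. For $\tau\in T$, we can make the $V$-component of $y_{\fq_\tau}$ equal to $\eta_\tau$, because $\eta_\tau$ is a combination of the $\xi_{\tau'}$ with $\tau'\ne\tau$. By Lemma \ref{presentation}, this gives (a).

For $\tau\ne\tau_0$, the $\Fp^{S_0}$-component of $y_{\fq_\tau}$ is still at our disposal. The map $H_1(G_1)\to H_1(Q)=H_1(G_2)^+$ kills $V$ and is bijective on $\Fp^{S_0}$. We choose this component so that $y_{\fq_\tau}$ maps to $u_{c(\tau)}$ if $c(\tau)\le7$, and to $0$ if $c(\tau)\ge8$. This determines the even part of the image of the Frobenius of $v_\tau$, up to a nonzero scalar.

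At each step, the conditions imposed so far amount to prescribing a Frobenius element in a field $k_1^\dagger$ as in Lemma \ref{chebotarev}. This field is a $p$-extension of $k_1(\mu_p)$, so it is linearly disjoint from $k$ over $k_1$. If $c(\tau)\le7$, we require in addition that $\fq_\tau$ be inert in $k$. The Frobenius of $v_\tau$ then has even image, and (b) holds.

Suppose that $c(\tau)\ge8$. Consider three extensions of $k(\mu_p)$: the field $kk_1^\dagger$, the Kummer extension attached to $(E_k/p)^-$, and the extension cut out by $H^1(G_2)^-$. Let $\delta$ be the nontrivial character of $\Gal(k/k_1)$. The group $\Gal(k(\mu_p)/k_1)$ acts on their Galois groups through $\{1,\omega\}$, $\{\omega\delta\}$ and $\{\delta\}$ respectively. These four characters are distinct, so the three extensions are linearly disjoint. We may therefore choose $v_\tau$ of degree one so that, in addition, the odd part of the image of its Frobenius is $u_{c(\tau)}$, and $\log_{v_\tau}$ is a nonzero multiple of any given linear form on $(E_k/p)^-$. This space has dimension $n-1$, so Lemma \ref{colours} allows us to take these forms linearly independent.
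\end{proof}

\subsection{The group $G$}

Let $S$ be the set of primes of $k$ above $S_1$, together with the prime above $\fl$, and put
\[ G=G(k,S). \]
The set $S$ is stable under $\sigma$ and contains the primes above $S_2$. Since $[k:k_0]$ is prime to $p$, restriction gives a commutative square of surjections
\[ \xymatrix@R=16pt@C=22pt{ G\ar[r]\ar[d] & G_2\ar[d] \\ G_1\ar[r] & Q. } \]
We write
\[ N=\ker(G\to G_2),\quad R=\ker(G\to G_1),\quad N_i=\ker(G_i\to Q),\quad Z=N\cap R. \]
Lift $\sigma$ to an involution in $\Gal(k(S)/k_1)$. It acts compatibly on the four groups, and trivially on $G_1$ and $Q$.

The prime of $k_1$ above $\fl\cap k_0$ has norm $l^n\not\equiv1\pmod p$. Hence $G_1$ is the maximal pro-$p$ quotient of $\Gal(k(S)/k_1)=G\rtimes\langle\sigma\rangle$. It follows that $R$ is the normal subgroup generated by the elements $g^{-1}\sigma(g)$ with $g\in G$, and that $R\rtimes\langle\sigma\rangle$ has no quotient of order $p$. By Lemma \ref{G2}, the same holds for $N_2$ in $G_2$. In particular,
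\begin{equation} \label{odd}
H^1(R)^+=0\qquad\text{and}\qquad H^1(N_2)^+=0,
\end{equation}
and $R$ maps onto $N_2$. Hence $G/NR=Q$, and
\[ R/Z=N_2,\qquad N/Z=N_1. \]

\begin{proposition} \label{commute}
The group $N$ is finitely generated, $\sigma$ acts trivially on it, and it commutes with $R$. In particular, $Z$ is central in both $N$ and $R$.
\end{proposition}

\begin{proof}
We first compute the kernel of $H_1(G)\to H_1(G_2)$. By \eqref{H1}, the space $H_1(G)^-$ is spanned by the odd parts of the inertia generators above $\fl$ and $\fq$, together with the elements $x_{v_\tau}-\sigma x_{v_\tau}$ for $c(\tau)\ge8$. By Proposition \ref{G1}(c), the relations coming from the odd units express the latter elements in terms of the first two. So $\dim H_1(G)^-\le2$, and the surjection $H_1(G)^-\to H_1(G_2)^-$ is bijective. The kernel is therefore even, and is identified with $\ker(H_1(G_1)\to H_1(Q))=V$.

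The map $H^2(G_2)\to H^2(G)$ is injective. Indeed, $H^2(G_2)$ embeds in $\bigoplus_{v\in S_2}H^2(\cD_v)$ by Lemma \ref{koch}, and the groups $\cD_v$ are unchanged on passing from $k_2$ to $k$. Let $H=H_1(N)$, and let $I$ be the augmentation ideal of $\Fp\ps{G_2}$. The five-term exact sequence now gives a $\sigma$-equivariant isomorphism
\[ H/IH\cong V. \]

Consider the surjection
\[ H_1(G_2)\otimes V\cong I/I^2\otimes H/IH\lra IH/I^2H. \]
For $\tau\ne\tau_0$, the element $x_{v_\tau}$ lies in $N$, and its class in $V$ is a nonzero multiple of $\xi_\tau$. It commutes with $y_{v_\tau}$. By Proposition \ref{G1}(b), the above surjection therefore kills $u_{c(\tau)}\otimes\xi_\tau$. These tensors span $H_1(G_2)\otimes V$ by Lemma \ref{colours}. Thus $IH=I^2H$, and $IH=0$ by Nakayama's lemma.

We have shown that $H_1(N)\cong V$. So $N$ is finitely generated, and $\sigma$ acts trivially on $N/\Phi(N)$. As the order of $\sigma$ is prime to $p$, it acts trivially on $N$. For $x\in N$ and $g\in G$, we deduce that
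\[ gxg^{-1}=\sigma(gxg^{-1})=\sigma(g)\,x\,\sigma(g)^{-1}. \]
Hence the centralizer of $N$, which is a normal subgroup of $G$, contains every $g^{-1}\sigma(g)$. It therefore contains $R$.
\end{proof}

\section{Cohomology of the class field tower} \label{coh sec}

\subsection{Cup products}

We now compare cup products on $R$ and on its quotient $N_2$. Note that a cup product of two odd classes is even.

\begin{lemma} \label{vanish}
We have $H^2(R)^+=0$.
\end{lemma}

\begin{proof}
Let $U\subseteq\Phi(G_1)$ be an open normal subgroup of $G_1$, and let $U'$ be its preimage in $G$. Since $R$ is the intersection of the groups $U'$, it suffices to show that the inflation map $H^2(U)\to H^2(U')^+$ is surjective. It is injective by \eqref{odd} and the five-term exact sequence, so we need only compare dimensions.

Let $L$ be the fixed field of $U$, and put $L'=Lk$. Every prime of $S_1$ ramifies in $L$. By Lemma \ref{layer}, we have $U=G_L$ and $U'=G(L',S_\fl)$, where $S_\fl$ is the set of primes of $L'$ above $\fl$. The real places of $k_1$ split in $L$, and so Proposition \ref{cd2} gives
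\[ \chi(U)=(n+1)[L:k_1]=r_1(L)+r_2(L). \]
Comparing with \eqref{Bdim}, we find that $\dim H^2(U)=\dim B_\emptyset(L)$.

Each $w\in S_\fl$ is fixed by $\sigma$. The space $H^1(\cD_w)$ has a basis consisting of an even unramified character $\phi_0$ and an odd ramified character $\phi$. Then $H^2(\cD_w)$ is spanned by $\phi\cup\phi_0$ and the Bockstein of $\phi$, so it is odd. By Lemma \ref{koch},
\[ \dim H^2(U')^+\le\dim B_{S_\fl}(L')^+\le\dim B_\emptyset(L')^+=\dim B_\emptyset(L)=\dim H^2(U), \]
as required.
\end{proof}

Let $D\subseteq Q$ be a decomposition group at $\fl$. It is procyclic, so it has infinite index by Proposition \ref{cd2}. Let $C(Q/D)$ be the $Q$-module of locally constant $\Fp$-valued functions on $Q/D$, which we identify with the set of primes of $k_2\Q(S_0)$ above $\fl$. Each inertia subgroup of $N_2$ above $\fl$ has a unique generator on which $\psi$ takes the value $1$. Evaluation on these generators defines a $Q$-homomorphism
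\begin{equation} \label{evaluation}
H^1(N_2)\lra C(Q/D).
\end{equation}

\begin{lemma} \label{genus}
There is a $Q$-submodule $\Psi$ of $H^1(N_2)$, containing $\psi$, which is mapped isomorphically onto $C(Q/D)$ by \eqref{evaluation}.
\end{lemma}

\begin{proof}
Let $L/k_2$ be a finite Galois subextension of $k_2\Q(S_0)/k_2$. Then $L$ is a CM field with complex conjugation $\sigma$, and $\sigma$ acts trivially on $\Gal(L/k_2)$.

We claim that $L$ has no odd unramified character of order $p$. Otherwise it has one which is fixed by the $p$-group $\Gal(L/k_2)$. Since $H^2(\Gal(L/k_2))$ is even, this character extends to an odd character of $G_2$. The extension is unramified at $\fl$, $\fq$ and $\sigma\fq$, because $L/k_2$ is. It is therefore zero by Lemma \ref{G2}, which proves the claim.

We also have $(E_L/p)^-=0$. By class field theory, for each prime $w\mid\fl$ of $L$, there is thus a unique odd character $\psi_w$ of order $p$ which is unramified outside $w$ and agrees with $\psi$ on the inertia group at $w$. By Lemma \ref{layer}, it defines an element of $H^1(N_2)$, and \eqref{evaluation} sends this element to the characteristic function of the set of primes above $w$. By uniqueness, the characters $\psi_w$ are permuted by $Q$, and $\psi_w=\sum_{w'\mid w}\psi_{w'}$ over any larger field of the same kind. We take for $\Psi$ the span of the $\psi_w$, as $L$ and $w$ vary.
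\end{proof}

\begin{lemma} \label{cups}
The cup products of elements of $H^1(N_2)$ span an infinite subspace of $H^2(N_2)$.
\end{lemma}

\begin{proof}
By Lemma \ref{G2}, there is an odd character $\phi$ of $G_2$ with $\phi(x_\fq)\ne0$. Since $\psi(x_\fq)=0$ and $\psi(y_\fq)\ne0$, the class $\phi\cup\psi\in H^2(G_2)^+$ is nonzero on $\cD_\fq$. The map $\cD_\fq\to Q$ factors through $\Zp$, so this class is not inflated from $Q$. By \eqref{odd}, the even part of the Hochschild--Serre spectral sequence gives an exact sequence
\[ H^2(Q)\lra H^2(G_2)^+\lra H^2(N_2). \]
Hence $\phi\cup\psi\ne0$ in $H^2(N_2)$.

Suppose that the $Q$-submodule $\phi\cup\Psi$ of $H^2(N_2)$ is finite. Then an open normal subgroup $Q'$ of $Q$ acts trivially on it. Since $D$ has infinite index, we can choose $L$ as in the previous proof so that the image of $Q'$ in $\Gal(L/k_2)$ is not contained in that of $D$. Every orbit of $Q'$ on the primes $w\mid\fl$ of $L$ then has length divisible by $p$. The class $\phi\cup\psi_w$ depends only on the orbit of $w$, and so
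\[ \phi\cup\psi=\sum_{w\mid\fl}\phi\cup\psi_w=0 \]
in $H^2(N_2)$. This is a contradiction.
\end{proof}

\subsection{An abelian normal subgroup}

\begin{proposition} \label{abelian}
The group $Z$ is an abelian normal subgroup of $G$ which is not finitely generated.
\end{proposition}

\begin{proof}
It is normal by definition and abelian by Proposition \ref{commute}. By \eqref{odd}, the cup products in Lemma \ref{cups} are even. They vanish in $H^2(R)$ by Lemma \ref{vanish}. The exact sequence
\[ H^1(Z)^{N_2}\lra H^2(N_2)\lra H^2(R) \]
now shows that $H^1(Z)$ is infinite.
\end{proof}

\subsection{The third cohomology group}

\begin{proposition} \label{H3}
The group $G$ has an open subgroup $U'$ such that $H^3(U')$ is infinite.
\end{proposition}

\begin{proof}
The group $N$ is finitely generated, while its central subgroup $Z$ is not. Hence $N_1=N/Z$ is finitely generated but not finitely presented. In particular it is infinite, so the Frattini series of $G_1$ has a term $U\subseteq\Phi(G_1)$ such that $N_U=N_1\cap U$ is not contained in $\Phi(U)$. Let $\bar U\subseteq\Phi(Q)$ be the image of $U$ in $Q$, and let $U'$ be the preimage of $U$ in $G$. By Proposition \ref{cd2}, both $U$ and $\bar U$ have cohomological dimension at most two. Consider the spectral sequence
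\[ E_2^{i,j}=H^i(U,H^j(R))\Longrightarrow H^{i+j}(U'). \]
It is concentrated in the columns $i\le2$. So $E_2^{1,2}$ and the cokernel of $d_2:E_2^{0,2}\to E_2^{2,1}$ are both subquotients of $H^3(U')$.

We first show that $E_2^{2,1}$ is infinite. By Lemma \ref{standard}(b), we have $H_2(N_U)\ne0$. Computing with the resolution \eqref{resolution} for $G_1$, we see that $H_2(N_U)$ is the kernel of a map between free $\Fp\ps{\bar U}$-modules. The local ring $\Fp\ps{\bar U}$ has global dimension $\cd\bar U\le2$ \cite{Br}. Hence $H_2(N_U)$ is projective, and so it is a nonempty product of copies of $\Fp\ps{\bar U}$. Let $D'=D\cap\bar U$, and let $P$ be the preimage of $D'$ in $U$. As $D'$ has infinite index in $\bar U$, the space of coinvariants $H_2(N_U)_{D'}$ is infinite. As $D'$ is procyclic and torsion-free, this space embeds in $H_2(P)$. By Shapiro's lemma,
\[ H^2(U,C(\bar U/D'))=H^2(P) \]
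is infinite. Every character in $H^1(R)$ is odd and $\sigma$ acts trivially on $Z$, so $H^1(R)=H^1(N_2)$. By Lemma \ref{genus}, the $U$-module $C(\bar U/D')$ is a direct summand of $H^1(R)$. Thus $E_2^{2,1}$ is infinite.

If $E_2^{0,2}$ is finite, then the cokernel of $d_2$ is infinite and we are done. Suppose that $E_2^{0,2}$ is infinite. Choose $\theta\in H^1(U)$ which is nonzero on $N_U$. By Proposition \ref{commute}, the group $N_U$ acts trivially on $H^2(R)$. The composite
\[ H^0(U,H^2(R))\xrightarrow{\ \theta\,\cup\ }H^1(U,H^2(R))\lra\mathrm{Hom}(N_U,H^2(R)) \]
sends $c$ to the homomorphism $x\mapsto\theta(x)c$, so it is injective. Hence $E_2^{1,2}$ is infinite, and we are done in this case too.
\end{proof}

We can now prove the result announced in the introduction.

\begin{theorem} \label{main}
Let $p>1559$ be a prime which does not divide the class number of $\Q(\mu_5,2^{1/1559})$. Then there are infinitely many number fields $K$ whose $p$-class field tower group $G_K$ has the following properties.
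\begin{enumerate}
\item[$(a)$] It has an abelian normal subgroup which is not finitely generated.
\item[$(b)$] Each of its open subgroups has infinite cohomological dimension.
\item[$(c)$] The group $H^3(G_K,\Fp)$ is infinite.
\end{enumerate}
\end{theorem}

\begin{proof}
For each $v\in S$, the element $x_v$ has nonzero image in $H_1(G_1)$ or in $H_1(G_2)$. So no $x_v$ lies in $\Phi(G)$. Let $K$ be the fixed field of an open normal subgroup of $G$ contained in $\Phi(G)$. There are infinitely many such fields, since $G$ is infinite. Every prime of $S$ ramifies in $K$, and so Lemma \ref{layer} shows that $G_K$ is the open subgroup $\Gal(k(S)/K)$ of $G$.

If $U$ is any open subgroup of $G$, then $Z\cap U$ is an abelian normal subgroup of $U$, and it is not finitely generated by Proposition \ref{abelian}. This gives (a), and also (b) by Lemma \ref{standard}(c). Finally, $H^1(G_K)$ and $H^2(G_K)$ are finite. If $H^3(G_K)$ were finite as well, then Lemma \ref{standard}(b) would show that every open subgroup of $G$ has finite $H^3$. This contradicts Proposition \ref{H3}.
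\end{proof}

\begin{remark}
The theorem leaves out finitely many primes. This is because the field $k$ is fixed in advance, and we need $p$ to be prime to its degree and its class number. We see no reason for the remaining primes to behave differently, but our argument does not cover them. The theorem also does not decide whether $G_K$ always has a torsion-free open subgroup, since we have not determined the torsion of $Z$.
\end{remark}

\end{document}
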